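\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Fluctuation exponents for self-repelling polymers]{Fluctuation exponents for self-repelling Brownian polymers with long-range interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary one-dimensional self-repelling Brownian polymer whose interaction has a Fourier transform of order $|p|^\alpha$ at the origin. Tarr\`es, T\'oth and Valk\'o conjectured that its mean square displacement is of order $t^{4/(3+\alpha)}$. We prove this for every $0<\alpha<1$, provided that the interaction is eventually monotone, or that its Fourier transform is $|p|^\alpha$ times a Lipschitz function. For the maximal displacement we prove the conjectured lower bound for all $-1<\alpha<1$, without either assumption.
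\end{abstract}

\maketitle

\section{Main results}

\subsection{Introduction}

The {\sl self-repelling Brownian polymer} is a Brownian motion pushed by the negative gradient of its own smoothed occupation measure. It appeared in \cite{NRW,DR} and is the continuum counterpart of the ``true'' self-avoiding walk of \cite{APP}. In one dimension it is the solution of
\begin{equation}\label{sde}
X_t=B_t+\int_0^t\Bigl(\xi(X_s)-\int_0^s b'(X_s-X_u)\,du\Bigr)ds .
\end{equation}
Here $B$ is a standard Brownian motion and $\xi$ is an initial drift field. The {\sl interaction} is a smooth function
\[
b(x)=\frac1{2\pi}\int e^{ipx}\,\hat b(p)\,dp,
\]
with $\hat b$ even, nonnegative and integrable. We always take $\xi$ to be the centered stationary Gaussian field with covariance $b$, independent of $B$. Tarr\`es, T\'oth and Valk\'o \cite{TTV} discovered that with this choice the drift field seen from $X_t$ is stationary in time.

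The size of $X_t$ should depend only on the {\sl infrared exponent} $\alpha\in(-1,1)$, defined by
\begin{equation}\label{IR}
0<\liminf_{p\to0}|p|^{-\alpha}\hat b(p)\le\limsup_{p\to0}|p|^{-\alpha}\hat b(p)<\infty .
\end{equation}
Put
\[
H=\frac{1-\alpha}2\qquad\text{and}\qquad \zeta=\frac1{2-H}=\frac2{3+\alpha}.
\]
Over an interval of length $\ell$ the potential $\int_0^x\xi$ fluctuates by $\ell^H$. A polymer that spends time $t$ in this interval changes the potential by about $t\ell^{-1-\alpha}$. The two quantities match when $\ell=t^\zeta$. Conjecture 2 of \cite{TTV} states accordingly that
\begin{equation}\label{conj}
\E X_t^2\asymp t^{4/(3+\alpha)} .
\end{equation}
The bounds proved in \cite{TTV} are
\begin{equation}\label{old}
t^{(5-2\alpha+\alpha^2)/4}\lesssim \E X_t^2\lesssim t^{(3-\alpha)/2},
\end{equation}
the first one in the sense of Laplace transforms. Giles and Gr\"afner \cite{GG} recently extended \eqref{old} to singular interactions, with the same exponents. We know of no better published bounds. Neither exponent in \eqref{old} agrees with \eqref{conj} for any $\alpha\in(-1,1)$.

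The contributions of this paper are the following.
\begin{enumerate}
\item[(i)] We prove \eqref{conj} for the whole range $0<\alpha<1$, under a regularity condition on the tail of $b$. The interaction need not be small, and both bounds hold at every time $t\ge1$.
\item[(ii)] Under the same hypotheses, $|X_t|$ is of order $t^\zeta$ with probability bounded away from zero, and the rescaled paths are tight.
\item[(iii)] For all $-1<\alpha<1$, assuming only \eqref{IR}, we prove the lower bound of \eqref{conj} for the maximal displacement.
\end{enumerate}

Three methods are relevant to this problem.
\begin{enumerate}
\item[(a)] \emph{Ray--Knight theorems} give exponents and scaling limits for special walks whose local time is a Markov process in the space variable \cite{T,TW,KMMP}. A long-range interaction destroys this property.
\item[(b)] The \emph{resolvent method} of \cite{LQSY} needs little beyond an invariant measure, and it is the source of \eqref{old}. It can also carry a sharp exponent from one model to another, as was done for exclusion processes in \cite{Seth,QV}.
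\item[(c)] The \emph{coupling method} identifies the exponents of stationary growth models and directed polymers \cite{CG,BS,S}. An exact formula relates a second moment to the response of the system to a change of its boundary data. Monotonicity then bounds this response by a lower power of the same moment.
\end{enumerate}

Our proof adapts the version of (c) that Moreno Flores, Sepp\"al\"ainen and Valk\'o \cite{MSV} developed for directed polymers at intermediate disorder. As there, we close the moment inequality in a discretized model, uniformly as the interaction vanishes, and then pass to the continuum. The lower bound comes, as there, from a Cameron--Martin shift of the Gaussian data in a window of the size of the fluctuations.

The obstacle is that \eqref{sde} has no apparent monotonicity. But when $\alpha>0$ we have $\int b=0$, and the polymer is attracted by the distant part of its trail. We show that if all the repulsion is concentrated on the nearest lattice edges, the resulting walk is monotone. We then return to the smooth interaction by a comparison in the spirit of (b).

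We do not prove the upper bound of \eqref{conj} for $\alpha\le0$, nor for interactions that satisfy \eqref{IR} but have irregular tails. Note that \cite{TTV} assumes $b\in L^1$, which forces $\alpha\ge0$.

\medskip
\noindent\textsc{Organization of the paper.} The theorems on the polymer are stated in Section \ref{s:pol}. The lattice walk is defined in Section \ref{s:walk} and analyzed in Section \ref{s:pfwalk}. Section \ref{s:pfpol} contains the proofs for the polymer. One elementary lemma on Fourier transforms is left to Section \ref{s:facts}.

\medskip
\noindent\textsc{Notation and conventions.} We write $X_t^*=\max_{s\le t}|X_s|$, and $\|Y\|_s$ for the $L^s$ norm of a random variable. The constant $C$ may change from line to line. It depends on the interaction, but never on $t$, on the lattice spacing $\e$, or on a test function.

\subsection{The Brownian polymer}\label{s:pol}

Our main theorem identifies the exponent.

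\begin{theorem}\label{t:main}
Let $0<\alpha<1$, and let $b$ be integrable and satisfy \eqref{IR}. Assume one of the following:
\begin{enumerate}
\item[(A)] $b$ is monotone on some half-line $[x_0,\infty)$;
\item[(B)] $|p|^{-\alpha}\hat b(p)$ extends to a Lipschitz function in a neighborhood of $0$.
\end{enumerate}
Then there are constants $0<\delta,C<\infty$ such that for all $t\ge1$
\begin{equation}\label{main1}
C^{-1}t^{4/(3+\alpha)}\le \E X_t^2\le \E (X_t^*)^2\le Ct^{4/(3+\alpha)}
\end{equation}
and
\begin{equation}\label{main2}
\bP\{|X_t|\ge\delta t^\zeta\}\ge\delta .
\end{equation}
Moreover, the processes $(n^{-\zeta}X_{ns})_{s\ge0}$, $n=1,2,\dotsc$, are tight in $C[0,\infty)$.
\end{theorem}

Condition (A) says that the force $-b'$ does not change sign at large distances. Condition (B) covers, for example, $\hat b(p)=|p|^\alpha e^{-p^2}$. The next result needs neither condition, and $b$ need not be integrable.

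\begin{theorem}\label{t:lower}
Let $-1<\alpha<1$ and assume \eqref{IR}. Then $\E(X_t^*)^2\ge C^{-1}t^{4/(3+\alpha)}$ for all $t\ge1$.
\end{theorem}

\subsection{A lattice walk with weak interaction}\label{s:walk}

Let $0<\alpha<1$. Let $k\ge0$ be an even integrable function, nonincreasing on $[0,\infty)$, such that
\begin{equation}\label{b0}
\hat b_0(p):=\int(1-\cos px)\,k(x)\,dx\le C\min(|p|^\alpha,1).
\end{equation}
This is the Fourier transform of $b_0=(\int k)\delta_0-k$. For $0<\e\le1$, let $(\gamma(x))_{x\in\bZ}$ be the centered stationary Gaussian sequence with covariance
\begin{equation}\label{c}
\begin{aligned}
c(x)&=\frac1{2\pi}\int e^{i\e xp}\,\hat b_0(p)\frac{4\sin^2(\e p/2)}{p^2}\,dp\\
&=\e\,\ind\{x=0\}\int k-\int(\e-|z|)^+k(\e x+z)\,dz .
\end{aligned}
\end{equation}

The walk $S_n$ starts at $0$ in a field $g\in\bR^{\bZ}$. From site $x$ it steps to $x\pm1$ with probability proportional to $e^{\pm g(x)}$. Each crossing of the edge $\{y,y+1\}$, in either direction, adds $c(\cdot-y-1)-c(\cdot-y)$ to the field. Walks of this type with finite range were studied by Erschler, T\'oth and Werner \cite{ETW}.

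Let $\mu_\pm$ be the law of $\gamma\pm c$. We take the initial field to have law $\pi=\frac12(\mu_++\mu_-)$.

\begin{theorem}\label{t:walk}
There is a constant $C$ such that for all $t\ge1$
\[
\limsup_{\e\to0}\ \e^2\,\E\max_{n\le\lceil t/\e^2\rceil}S_n^2\le Ct^{4/(3+\alpha)} .
\]
\end{theorem}

\section{Proofs for the lattice walk}\label{s:pfwalk}

We first record the stationary structure, then prove monotonicity, and finally combine the two.

\subsection{Preliminaries}

Let $g_n$ be the field at time $n$ seen from $S_n$, let $\sigma_n=S_n-S_{n-1}$, and let $\tau g=g(\cdot+1)$. The Markov chain $g_n$ moves from $g$ to
\[
\cR_\pm g=\tau^{\pm1}(g\mp c)\pm c\quad\text{with probability}\quad p_\pm(g)=\frac{e^{\pm g(0)}}{2\cosh g(0)} .
\]
By the Cameron--Martin formula, $\mu_\pm$ has density $e^{\pm g(0)-c(0)/2}$ with respect to the law of $\gamma$. Hence $p_\pm\,d\pi=\frac12d\mu_\pm$. Since $\cR_\pm$ preserves $\mu_\pm$,
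\begin{equation}\label{stat}
\bP\{\sigma_1=\pm1,\ g_0\in\cdot\,\}=\bP\{\sigma_1=\pm1,\ g_1\in\cdot\,\}=\tfrac12\mu_\pm .
\end{equation}
In particular $\pi$ is stationary. (Left and right jumps are treated separately in the same way in \cite{ETW}.) The map $g\mapsto-g(-\,\cdot)$ preserves $\pi$ and exchanges left and right, so $S$ and $-S$ have the same law.

From \eqref{c} and the monotonicity of $k$,
\begin{equation}\label{cprop}
\sum_x|c(x)|\le C\e,\qquad \kappa_j:=c(j+1)-c(j)\ge0\quad\text{for }j\ge1 .
\end{equation}

If $Y_0=0$ and $(Y_j)$ has stationary increments, then splitting $[0,j]$ into dyadic blocks gives
\begin{equation}\label{dyadic}
\Bigl\|\max_{j\le2^J}|Y_j|\Bigr\|_2\le\sum_{i=0}^J2^{(J-i)/2}\|Y_{2^i}\|_2 .
\end{equation}

Define the centered variables
\[
w_x=1-e^{-2\gamma(x)-2c(0)},\qquad W_j=w_0+\dots+w_{j-1}.
\]

\begin{lemma}\label{l:W}
Let $\ell\ge1$, $N=\lceil\ell/\e\rceil$ and $W^*=\max_{j\le2N}|W_j|$. Then $\|W^*\|_2\le C\ell^H$ for all $\e$ small enough in terms of $\ell$. The constant does not depend on $\ell$.
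\end{lemma}

\begin{proof}
By \eqref{b0} and \eqref{c}, a sum of $j$ consecutive values of $\gamma$ has variance
\[
\frac1{2\pi}\int\hat b_0(p)\frac{4\sin^2(\e jp/2)}{p^2}\,dp\le C(\e j)^{2H}.
\]
By Dudley's bound and Gaussian concentration, the largest of the first $2N$ partial sums, in absolute value, has $L^2$ norm at most $C\ell^H$.

The sequence $w_x-2\gamma(x)$ has covariance $e^{4c(x)}-1-4c(x)$, which lies between $0$ and $Cc(x)^2$. By \eqref{cprop}, a sum of $j$ consecutive terms has variance at most $C\e^2j$. By \eqref{dyadic} this sequence contributes at most $C\e\sqrt N\log(2N)$, which tends to $0$ with $\e$.
\end{proof}

\subsection{Monotonicity}

Let $M_n=\max_{0\le j\le n}S_j$, and let $m_n(g)$ be the expectation of $M_n$ when the initial field is $g$. The next lemma says that forcing the first step to the right can only increase the maximum. Passing from ordered departures to ordered hitting times, as in Step 2, is an idea of Holmes and Salisbury \cite{HS}. Step 1 shows that the long-range interaction respects the order.

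\begin{lemma}\label{l:mono}
For all $g\in\bR^\bZ$ and $n\ge0$, we have $m_n(g)\le1+m_n(\cR_+g)$.
\end{lemma}

\begin{proof}
Attach to each site a sequence of independent uniform variables. At its $i$th departure from a site, the walk steps right if the $i$th variable there is less than the current probability of a right step. Let $S'$ use the same initial field and the same variables as $S$, except that its first step is forced to the right.

Let $R_n(y)$ and $L_n(y)$ count the right and left departures of $S$ from $y$ during its first $n$ steps. Primes refer to $S'$. Call a pair of times $(n,n')$ \emph{bad at $y$} if
\[
R'_{n'}(y)<R_n(y)\quad\text{and}\quad L'_{n'}(y)>L_n(y).
\]

\emph{Step 1: there is no bad pair.} Suppose otherwise, and take a pair $(n,n')$, bad at some site $x$, with $n+n'$ minimal. Then $n,n'\ge1$, and neither $(n-1,n')$ nor $(n,n'-1)$ is bad at $x$. Therefore step $n$ of $S$ goes right from $x$, step $n'$ of $S'$ goes left from $x$, and before these steps both counts at $x$ agree for the two walks.

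Evaluate all counts at times $n-1$ and $n'-1$. Both walks have then gone from $0$ to $x$, so for every $y$
\[
\Delta(y):=R'(y)-R(y)=L'(y+1)-L(y+1).
\]
The walk $S'$ has crossed the edge $\{y,y+1\}$ exactly $2\Delta(y)$ more times than $S$. We know that $\Delta(x-1)=\Delta(x)=0$.

Suppose that $y>x$ and $\Delta(y-1)\ge0>\Delta(y)$, that is, $L'(y)\ge L(y)$ and $R'(y)<R(y)$. Then $S$ has visited $y$, and its last departure from $y$ was to the left. Stopping $S$ just before that departure produces a pair that is bad at $y$, against minimality. By induction, $\Delta(y)\ge0$ for all $y\ge x$.

Suppose next that $y<x$ and $\Delta(y)\le0<\Delta(y-1)$. The last departure of $S'$ from $y$ was to the right, and stopping $S'$ just before it again produces a bad pair. Thus $\Delta(y)\le0$ for all $y<x$.

The field that $S'$ sees at $x$ therefore exceeds the field that $S$ sees by
\[
2\sum_{j\ge1}\kappa_j\bigl(\Delta(x+j)-\Delta(x-1-j)\bigr)\ge0,
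\]
where we used \eqref{cprop}. Either the next step of $S'$ is the forced one, or both walks use the same uniform variable. As $S$ steps right, so does $S'$. This is a contradiction.

\emph{Step 2: $M_n\le M'_n$ for all $n$.} Suppose that $S$ first reaches $z\ge1$ at time $n$ and that $S'$ has not reached $z$ by then. Evaluate all counts at time $n$, and put $x=S'_n<z$. The counts vanish at sites $y\ge z$. For $y<z$,
\[
R'(y)-R(y)=L'(y+1)-L(y+1)-\ind\{y\ge x\}.
\]
Hence $L'(y+1)\le L(y+1)$ implies $R'(y)\le R(y)-\ind\{y\ge x\}$. This in turn implies $L'(y)\le L(y)$. Otherwise $(n,n)$ would be bad at $y$ if $y\ge x$, while for $y<x$ we would get a bad pair by stopping $S'$ just before its last departure from $y$.

By downward induction these inequalities hold for all $y<z$. Summing them shows that $S'$ has made fewer steps than $S$, a contradiction.

After its first step, $S'$ is a walk started from $1$ that sees the field $\cR_+g$. So for $n\ge1$ we get $m_n(g)\le1+m_{n-1}(\cR_+g)\le1+m_n(\cR_+g)$. The case $n=0$ is trivial.
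\end{proof}

\subsection{Upper bound for the lattice walk}

\begin{proof}[Proof of Theorem \ref{t:walk}]
Let $\ell=t^\zeta$, so that $t\ell^H=\ell^2$. Take $N$, $W^*$ and $\e$ as in Lemma \ref{l:W}.

We start from Lindley's recursion $M_{n+1}=(\sigma_1+\widetilde M_n)^+$, where $\widetilde M_n=\max_{0\le j\le n}(S_{j+1}-S_1)$. Square it and use \eqref{stat}:
\begin{equation}\label{lindley}
\E M_{n+1}^2-\E M_n^2\le1+\mu_+(m_n)-\mu_-(m_n)=1+\E[h_0w_0],
\end{equation}
where $h_x=m_n(\tau^x\gamma+c)\ge0$. The equality holds because $d\mu_-/d\mu_+=e^{-2g(0)}$. Thus the growth of the second moment is controlled by the response of $m_n$ to a shift of the Gaussian field.

The sequence $(h_x,w_x)$ is stationary, and $\E h_0^2\le2\E M_n^2$ because $\mu_+\le2\pi$. Lemma \ref{l:mono} says that
\[
J_x:=1+h_x-h_{x-1}\ge0 .
\]
Define the centered stationary sequence
\[
\Theta_x=\frac1N\sum_{j=1}^{N-1}(w_x+\dots+w_{x+j-1}).
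\]
It satisfies $w_0=N^{-1}W_N+\Theta_0-\Theta_1$, and $|\Theta_x|\le2W^*$ for $1\le x\le N$. By stationarity and the positivity of $J$,
\[
\E[h_0(\Theta_0-\Theta_1)]=\E[\Theta_0J_0]=\frac1N\,\E\sum_{x=1}^N\Theta_xJ_x\le\frac2N\,\E\bigl[W^*(N+h_N)\bigr].
\]
Together with Lemma \ref{l:W} this gives
\[
\E[h_0w_0]\le\|W^*\|_2\Bigl(2+\frac{3\|h_0\|_2}N\Bigr)\le C\ell^H\Bigl(1+\frac{\|M_n\|_2}N\Bigr).
\]
Insert this in \eqref{lindley} and sum over $n<n_0:=\lceil t/\e^2\rceil$. Since $n_0\ell^H\le2N^2$,
\[
\|M_{n_0}\|_2^2\le CN^2+CN\|M_{n_0}\|_2 .
\]
Hence $\|M_{n_0}\|_2\le CN$. By symmetry the minimum of the walk obeys the same bound.
\end{proof}

\section{Proofs for the Brownian polymer}\label{s:pfpol}

We turn Theorem \ref{t:walk} into a functional inequality for the singular interaction $b_0$, and then transfer that inequality to $b$. Until Section \ref{s:lb} we assume the hypotheses of Theorem \ref{t:main}, and $k$ is the function provided by Lemma \ref{l:k}. Fix $t\ge1$ and set
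\[
\lambda=1/t,\qquad \ell=t^\zeta,\qquad\text{so that}\quad\lambda\ell^2=\ell^H .
\]

\subsection{Preliminaries}

We realize all Gaussian fields as functions of one white noise. By the chaos expansion in Fourier variables \cite{J}, its $L^2$ space is $\cH=\bigoplus_{n\ge0}L^2_{\rm sym}(\bR^n)$, with norm $\|\cdot\|$. The components of a vector $\psi$ are its kernels $\psi_n$.

Let $P$ be multiplication by $p_1+\dots+p_n$. Translation by $x$ is $T_x=e^{ixP}$, and $\nabla=iP$. For a real even function $h$, the creation and annihilation operators are
\[
(a^*(h)\psi)_{n+1}=\frac1{\sqrt{n+1}}\sum_{j=1}^{n+1}h(p_j)\psi_n(\hat p_j),\qquad
(a(h)\psi)_{n-1}=\sqrt n\int h(p)\psi_n(p,\cdot)\,dp,
\]
where $\hat p_j$ stands for all variables other than $p_j$. Put $r=(\hat b/2\pi)^{1/2}$ and $r_0=(\hat b_0/2\pi)^{1/2}$. Then $\xi(x)=T_x\varphi$ with $\varphi=a^*(r)1$. Define
\[
A=a^*(r)\nabla+\nabla a(r),\qquad A_0=a^*(r_0)\nabla+\nabla a(r_0),
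\]
and
\[
\|\psi\|_\pm=\bigl\|(\lambda+\tfrac12P^2)^{\pm1/2}\psi\bigr\| .
\]
The function $r_0$ is bounded but not square integrable, so $A_0\psi$ is understood kernel by kernel.

Let $\cP$ be the set of real random variables $\psi\in\cH$ with finitely many nonzero kernels and $\|\psi\|_+<\infty$. Let $\cP_c\subset\cP$ consist of those whose kernels have compact support.

We use three results of \cite{TTV}, valid for every integrable interaction.
\begin{enumerate}
\item[(T1)] The drift field seen from $X_t$ is a stationary Markov process, and $\E[X_tB_t]=t$ (Theorem 1 and Section 3.1). In particular $X$ has stationary increments.
\item[(T2)] The generator $G$ of this process, acting on square integrable functions of $\xi$, is the closure of $\frac12\nabla^2+A$ from $\cC$ (Sections 2.2--2.3). Here $\cC$ is the space of smooth compactly supported functions of finitely many variables $\int v\xi$, with $v$ in the Schwartz class.
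\item[(T3)] $\E X_t^2\le Ct\bigl(1+2\ip{\varphi}{(\lambda-G)^{-1}\varphi}\bigr)$ for $\lambda=1/t$ (Lemma 1 and the formula for the Laplace transform in Section 4).
\end{enumerate}

\subsection{The weak interaction limit}

\begin{proposition}\label{p:K0}
For all $\psi\in\cP_c$,
\[
\Bigl|\int r_0\psi_1\,dp\Bigr|\le C\ell^{H/2}\bigl(\|\psi\|_++\|A_0\psi\|_-\bigr).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the resolvent of the walk.} Let $\P$ be the transition operator of the chain $g_n$. Put $v(g)=\tanh g(0)$, $z=(1+\lambda\e^2)^{-1}$ and $u=\e\sum_{n\ge0}z^{n+1}\P^nv$. The bounded function $u$ solves
\begin{equation}\label{res}
\lambda u+\e^{-2}(1-\P)u=\e^{-1}v .
\end{equation}
By \eqref{stat}, $\pi(v\,\P^nv)=\E[\sigma_1\sigma_{n+2}]$. Therefore
\[
1+2\e^{-1}\pi(uv)=\frac{(1-z)^2}z\sum_{n\ge0}z^n\,\E S_n^2 .
\]
Theorem \ref{t:walk} and the stationarity of the increments give $\|S_n\|_2\le C\ell\e^{-1}(1+n\lambda\e^2)$ for small $\e$. Consequently
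\begin{equation}\label{uv}
\e^{-1}\pi(uv)\le C\lambda\ell^2=C\ell^H .
\end{equation}

\emph{Step 2: the equation in $\cH$.} Let
\[
r_\e(p)=r_0(p)\frac{\sin(\e p/2)}{\e p/2},\qquad a_\e=a(r_\e),
\]
and realize $\gamma(x)=\e T_{\e x}a_\e^*1$. This agrees with \eqref{c}, and $\e^2\int r_\e^2=c(0)\le C\e$.

For a random variable $\psi$, let $\psi^\pm$ be its image under the Cameron--Martin shift that turns $\gamma$ into $\gamma\pm c$. Thus $\psi^\pm=e^{\pm\e a_\e}\psi$ for $\psi\in\cP$. We identify $u$ with $u(\gamma)$, so that $u^\pm=u(\gamma\pm c)$.

Evaluate \eqref{res} at $\gamma$, multiply by $2e^{-c(0)/2}\cosh(\gamma(0))\,\psi$, and take expectations. By the Cameron--Martin formula and the form of $\cR_\pm$,
\begin{equation}\label{weak}
\sum_\pm\bigl\langle\psi^\pm,\bigl(\lambda+\e^{-2}(1-T_{\pm\e})\bigr)u^\pm\bigr\rangle=\e^{-1}\E[\psi^+-\psi^-].
\end{equation}
Put $P_\e=2\e^{-1}\sin(\e P/2)$, $\Lambda_\e=\lambda+\frac12P_\e^2$ and $\nabla_\e=i\e^{-1}\sin(\e P)$. The operator in \eqref{weak} equals $\Lambda_\e\mp\e^{-1}\nabla_\e$, and $\nabla_\e$ is antisymmetric. The choice $\psi=u$, together with \eqref{uv}, gives
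\begin{equation}\label{energy}
\|\Lambda_\e^{1/2}u^\pm\|^2\le C\ell^H .
\end{equation}
Also $\|u\|^2\le e^{c(0)/2}\pi(u^2)\le C\ell^H/\lambda$.

\emph{Step 3: the limit $\e\to0$.} Fix $\psi\in\cP_c$. Error terms in this step may depend on $\psi$ and $t$. Write $u^\pm=\bar u\pm\e\tilde u$ and $\psi^\pm=\bar\psi\pm\e\tilde\psi$. Then \eqref{weak} reads
\begin{equation}\label{weak2}
\E\tilde\psi=\frac12\sum_\pm\ip{\Lambda_\e\psi^\pm}{u^\pm}+\ip{\nabla_\e\tilde\psi}{\bar u}+\ip{\nabla_\e\bar\psi}{\tilde u}.
\end{equation}
The kernels of $\bar\psi$ and $\tilde\psi$ are supported in fixed compact sets. In norm,
\[
\bar\psi=\psi+O(\e^2),\qquad\tilde\psi=a(r_0)\psi+O(\e^2).
\]

For $\phi=\nabla_\e\bar\psi$, the Cameron--Martin formula gives $\ip\phi{u^\pm}=\ip{e^{\pm\e a_\e^*}\phi}u$. Hence
\[
\ip\phi{\tilde u}-\ip{a_\e^*\phi}{\bar u}
=\e^{-1}\bigl\langle\bigl(\sinh(\e a_\e^*)-\e a_\e^*\cosh(\e a_\e^*)\bigr)\phi,\,u\bigr\rangle=O(\e^{1/2}).
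\]
Indeed, the power series starts with the cubic term, and if $\phi$ has degree at most $n$, then
\[
\|(\e a_\e^*)^j\phi\|^2\le c(0)^j\,\frac{(n+j)!}{n!}\,\|\phi\|^2 .
\]
So the last two terms of \eqref{weak2} add up to $\ip{\nabla a(r_0)\psi+a_\e^*\nabla\psi}{\bar u}+o(1)$. By \eqref{energy} and the Cauchy--Schwarz inequality,
\[
\Bigl|\int r_0\psi_1\Bigr|\le C\ell^{H/2}\Bigl(\|\psi\|_++\bigl\|\Lambda_\e^{-1/2}\bigl(\nabla a(r_0)\psi+a_\e^*\nabla\psi\bigr)\bigr\|\Bigr)+o(1).
\]

The last norm tends to $\|A_0\psi\|_-$ by dominated convergence. Only the creation term needs a comment. Its $j$th summand is supported where $P-p_j$ is bounded, and
\[
|r_\e(p_j)|\le C\min\Bigl(1,\frac{|P_\e|+|P-p_j|}{|p_j|}\Bigr).
\]
On that support $\Lambda_\e^{-1/2}|r_\e(p_j)|$ is therefore bounded, uniformly in $\e$, by a multiple of the square integrable function $\min(1,|p_j|^{-1})$.
\end{proof}

\subsection{Upper bound for the polymer}

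By Lemma \ref{l:k}, the ratio $\varrho=\hat b_0/\hat b$ is Lipschitz near $0$ and $\varrho(0)=1$. For a small $p_0\in(0,1]$ define
\[
\chi(p)=(1-|p|/p_0)^+,\qquad\theta=\chi\sqrt\varrho,\qquad q=\chi\varrho-1,\qquad\omega(p)=\min(|p|,1),
\]
with $\theta=0$ and $q=-1$ outside $[-p_0,p_0]$. Fix $p_0$ so small that $\varrho$ is Lipschitz on $[-p_0,p_0]$ and $\theta\le e^{-\omega}$. The functions $\chi$ and $q$ are even, bounded and Lipschitz, and $q(0)=0$. Moreover,
\begin{equation}\label{theta}
\theta r=\chi r_0,\qquad\theta r_0=(1+q)r .
\end{equation}
Because $\alpha>0$,
\begin{equation}\label{int}
\int\frac{r^2}\omega\,dp+\int_{-1}^1\frac{r_0^2}\omega\,dp<\infty .
\end{equation}

Let $\Gamma$ be the contraction that multiplies $\psi_n$ by $\theta(p_1)\cdots\theta(p_n)$. It commutes with $P$, and
\[
\Gamma a^*(h)=a^*(\theta h)\Gamma,\qquad a(h)\Gamma=\Gamma a(\theta h).
\]
Its purpose is to make creation operators bounded. For a function $s(p,Q)$ of two variables, define $a^*[s]$ like $a^*(h)$, with $s(p_j,P-p_j)$ in place of $h(p_j)$.

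\begin{lemma}\label{l:cre}
The operator norm of $a^*[s]\Gamma$ satisfies
\[
\|a^*[s]\Gamma\|^2\le\sup_Q\int\frac{|s(p,Q)|^2}{\omega(p)}\,dp .
\]
\end{lemma}

\begin{proof}
Let $y_j=\sum_{i\ne j}\omega(p_i)$. Then $\sum_i\omega(p_i)\le1+y_j$ and $\prod_{i\ne j}\theta(p_i)\le e^{-y_j}$. By the Cauchy--Schwarz inequality with weights $\omega(p_j)$,
\[
|(a^*[s]\Gamma\psi)_{n+1}|^2\le\frac1{n+1}\sum_{j=1}^{n+1}\frac{|s(p_j,P-p_j)|^2}{\omega(p_j)}\,(1+y_j)e^{-2y_j}\,|\psi_n(\hat p_j)|^2 .
\]
Use $(1+y)e^{-2y}\le1$, and integrate the $j$th term first over $p_j$.
\end{proof}

\begin{proposition}\label{p:K}
For all $\psi\in\cP$,
\begin{equation}\label{K}
|\ip\varphi\psi|\le C\ell^{H/2}\bigl(\|\psi\|_++\|A\psi\|_-\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We apply Proposition \ref{p:K0} to $\psi'=\chi(P)\Gamma\psi\in\cP_c$. Clearly $\|\psi'\|_+\le\|\psi\|_+$. By \eqref{theta},
\[
\Bigl|\ip\varphi\psi-\int r_0\psi_1'\Bigr|=\Bigl|\int r\,\bigl(1-\chi(1+q)\bigr)\psi_1\Bigr|\le C\|P\psi\|\le C\|\psi\|_+ .
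\]
It remains to show that
\begin{equation}\label{goal}
\|A_0\psi'\|_-\le C\bigl(\|\psi\|_++\|A\psi\|_-\bigr).
\end{equation}

Introduce the symbols
\[
s_1(p,Q)=r_0(p)\frac{\chi(Q)-\chi(p)}{p+Q},\qquad s_2(p,Q)=r(p)\frac{q(p)-q(Q)}{p+Q}.
\]
Since $\chi$ and $q$ are even, bounded and Lipschitz,
\[
|s_1(p,Q)|\le\frac{Cr_0(p)}{1+|p+Q|},\qquad|s_2(p,Q)|\le Cr(p).
\]
By \eqref{int} and Lemma \ref{l:cre}, the operators
\begin{equation}\label{ops}
a^*[s_1]\Gamma,\qquad a^*[s_2]\Gamma,\qquad a^*(\theta r_0)\Gamma,\qquad a^*(\theta r)\Gamma
\end{equation}
are bounded, and hence so are their adjoints.

The commutation rules for $\Gamma$ and \eqref{theta} give
\begin{equation}\label{dec}
A_0\psi'=\Gamma A\psi+Pa^*[s_1]\Gamma\nabla\psi+\nabla\,\Gamma a(\theta r_0)(\chi(P)-1)\psi+\nabla\,\Gamma a(qr)\psi .
\end{equation}
The first term has norm $\|\Gamma A\psi\|_-\le\|A\psi\|_-$. Note that $\|P\phi\|_-\le\sqrt2\,\|\phi\|$ and $|\chi(P)-1|\le C|P|$. By \eqref{ops}, the second and third terms therefore contribute at most $C\|P\psi\|$.

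For the last term we must bound $\|\Gamma a(qr)\psi\|$. The adjoint of the identity $a^*(qr)=a^*(r)q(P)+Pa^*[s_2]$ yields
\[
\Gamma a(qr)\psi=q(P)\Gamma a(r)\psi+(a^*[s_2]\Gamma)^*P\psi .
\]
The definition of $A$ yields
\[
q(P)\Gamma a(r)\psi=\frac{q(P)}{iP}\Bigl(\Gamma A\psi-a^*(\theta r)\Gamma\nabla\psi\Bigr),
\]
where the quotient is set to $0$ at $P=0$. Since $\lambda\le1$,
\[
\Bigl|\frac{q(P)}P\Bigr|\le\frac C{1+|P|}\le C(\lambda+\tfrac12P^2)^{-1/2}.
\]
With \eqref{ops} this shows that $\|\Gamma a(qr)\psi\|\le C\|A\psi\|_-+C\|P\psi\|$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of the upper bound and of tightness in Theorem \ref{t:main}]
Put $D=\ip\varphi{(\lambda-G)^{-1}\varphi}$. By (T2) there are $f_j\in\cC$ with
\[
f_j\to(\lambda-G)^{-1}\varphi\qquad\text{and}\qquad(\lambda+\tfrac12P^2-A)f_j\to\varphi .
\]
Since $A$ is antisymmetric, $\|f_j\|_+^2\to D$.

Let $\psi^{(j)}$ be the sum of the components of $f_j$ of odd degree. The operator $A$ changes the parity of the degree, and $\varphi$ has degree one. The even part of the second limit is therefore
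\[
(\lambda+\tfrac12P^2)(f_j-\psi^{(j)})-A\psi^{(j)}\to0 .
\]
Hence $\limsup\|A\psi^{(j)}\|_-\le\sqrt D$. Also $\|\psi^{(j)}\|_+\le\|f_j\|_+$ and $\ip\varphi{\psi^{(j)}}\to D$.

Every $f\in\cC$ satisfies $\sum_nn(\|f_n\|^2+\|Pf_n\|^2)<\infty$, where $f_n$ are its kernels. So \eqref{K} extends to $\psi^{(j)}$ by truncating the degree. We obtain $D\le C\ell^{H/2}\sqrt D$, that is, $D\le C\ell^H$. By (T3),
\begin{equation}\label{ub}
\E X_t^2\le Ct\ell^H=Ct^{2\zeta}\qquad\text{for all }t\ge1 .
\end{equation}

Let $\bar X$ be the linear interpolation of $X$ between integer times. The drift in \eqref{sde} is stationary, so $\|X_1^*\|_2<\infty$. Therefore
\begin{equation}\label{interp}
\E\max_{s\le t}|X_s-\bar X_s|^2\le Ct\qquad\text{for }t\ge1 .
\end{equation}
Since $\zeta>1/2$, the bounds \eqref{dyadic}, \eqref{ub} and \eqref{interp} give $\|X_t^*\|_2\le Ct^\zeta$. Finally, $\E(\bar X_s-\bar X_{s'})^2\le C|s-s'|^{2\zeta}$ for all $s,s'\ge0$. Kolmogorov's criterion and \eqref{interp} give tightness.
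\end{proof}

\subsection{Lower bound for the polymer}\label{s:lb}

Both lower bounds come from the next inequality.

\begin{proposition}\label{p:lb}
Let $-1<\alpha<1$ and assume \eqref{IR}. Put $s=16/(9-\alpha)<2$. Then for all $t\ge1$
\[
t\le C\,\|X_t\|_s\,\|X_t^*\|_2^{(1+\alpha)/2}.
\]
\end{proposition}

\begin{proof}
We first check that $\E[X_tB_t]=t$ and $X^*_t\in L^2$ even when $b$ is not integrable. The interactions $b(x)e^{-x^2/n}$ are integrable and have nonnegative Fourier transforms. They converge to $b$ in $C^2_{\rm loc}$, and their Gaussian fields converge in law to $\xi$ in $C^1_{\rm loc}$. By Gronwall's lemma, the solutions of \eqref{sde} converge in law, jointly with $B$. By (T1) their maxima on $[0,t]$ have $L^4$ norm at most $C\sqrt t+t\|\xi(0)\|_4$. Both claims therefore pass to the limit. In particular $N_0:=\|X_t^*\|_2\ge\sqrt t$.

Next we approximate a constant force in a window of size $N\ge N_0$ by a Cameron--Martin shift of $\xi$. Fix a smooth compactly supported function $\phi$ equal to $1$ on $[-1,1]$. Choose $p_1>0$ so that $\hat b(p)\ge C^{-1}|p|^\alpha$ for $0<|p|\le p_1$. Write
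\[
\phi(x/N)=h_N(x)+e_N(x),
\]
where $h_N$ contains the frequencies in $[-p_1,p_1]$ and $e_N$ the rest. Then $\sup|e_N|\le C/N$, and the squared Cameron--Martin norm of $h_N$ is
\[
\frac1{2\pi}\int_{-p_1}^{p_1}\frac{N^2|\hat\phi(Np)|^2}{\hat b(p)}\,dp\le CN^{1+\alpha}.
\]
So there is a Gaussian linear functional $\xi_N$ of $\xi$ with $\E[\xi_N\xi(x)]=h_N(x)$ and $\E\xi_N^2\le CN^{1+\alpha}$.

Replacing $\xi$ by $\xi+\eta h_N$ adds the drift $\eta h_N(X_u)$ to \eqref{sde}. The law of the new path can thus be computed either by the Cameron--Martin formula for $\xi$ or by Girsanov's formula for $B$. Differentiating both expressions at $\eta=0$ gives
\[
\E[\Phi\,\xi_N]=\E\Bigl[\Phi\int_0^th_N(X_u)\,dB_u\Bigr]
\]
for every bounded functional $\Phi$ of $(X_u)_{u\le t}$. If $\Phi$ vanishes when $X_t^*>N$, it follows that
\begin{equation}\label{CM}
\E[\Phi B_t]=\E[\Phi Y_N],\qquad\text{where}\quad Y_N=\xi_N+\int_0^te_N(X_u)\,dB_u .
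\end{equation}
Let $s'=16/(1-\alpha)$. Since $N\ge\sqrt t$, we have $\|Y_N\|_{s'}\le CN^{(1+\alpha)/2}$.

Put $N_j=2^jN_0$. Define $E_0=\{X_t^*\le N_0\}$ and $E_j=\{N_{j-1}<X_t^*\le N_j\}$ for $j\ge1$. By Chebyshev's inequality, $\bP(E_j)\le4^{1-j}$. Apply \eqref{CM} to $\Phi=X_t\ind_{E_j}$, and use H\"older's inequality with $\frac1s+\frac1{s'}+\frac{3+\alpha}8=1$:
\begin{align*}
t=\sum_{j\ge0}\E[X_t\ind_{E_j}Y_{N_j}]
&\le C\|X_t\|_s\sum_{j\ge0}N_j^{(1+\alpha)/2}\,\bP(E_j)^{(3+\alpha)/8}\\
&\le C\|X_t\|_s\,N_0^{(1+\alpha)/2}\sum_{j\ge0}2^{-j(1-\alpha)/4}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Since $\|X_t\|_s\le\|X_t^*\|_2$, Proposition \ref{p:lb} gives $t\le C\|X_t^*\|_2^{(3+\alpha)/2}$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{t:main}]
Insert the upper bound $\|X_t^*\|_2\le Ct^\zeta$ in Proposition \ref{p:lb}. Since $1-\zeta(1+\alpha)/2=\zeta$, we get
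\[
\|X_t\|_2\ge\|X_t\|_s\ge C^{-1}t^\zeta .
\]
This completes the proof of \eqref{main1}. By H\"older's inequality and \eqref{ub},
\[
C^{-1}\le\E|t^{-\zeta}X_t|^s\le\delta^s+C\,\bP\{|X_t|\ge\delta t^\zeta\}^{1-s/2}.
\]
Taking $\delta$ small gives \eqref{main2}.
\end{proof}

\section{Facts about the interaction}\label{s:facts}

Conditions (A) and (B) enter the proofs only through the following lemma.

\begin{lemma}\label{l:k}
Under the hypotheses of Theorem \ref{t:main} there is an even integrable function $k\ge0$, nonincreasing on $[0,\infty)$, such that \eqref{b0} holds and $\hat b_0/\hat b$ extends to a Lipschitz function near $0$ with value $1$ at $0$.
\end{lemma}

\begin{proof}
Since $\hat b_0\le2\int k$, the bound \eqref{b0} follows from \eqref{IR} and the claim about the ratio.

Assume (A). As $\hat b(0)=0$, we have $\hat b(p)=-\int(1-\cos px)b(x)\,dx$. If $b$ were nonincreasing on $[x_0,\infty)$, it would be nonnegative there. This would give $\hat b(p)\le Cp^2$, against \eqref{IR}. So $b$ is nondecreasing and nonpositive on $[x_0,\infty)$, and we may take $k(x)=-b(\max(|x|,x_0))$.

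The function $b+k$ has compact support. Hence
\[
e(p):=\hat b(p)-\hat b_0(p)=-\int(1-\cos px)(b+k)(x)\,dx
\]
satisfies $|e(p)|\le Cp^2$ and $|e'(p)|\le C|p|$. In particular $\hat b_0(p)\asymp|p|^\alpha$ near $0$.

Write $k(x)=\int\ind\{|x|<z\}\,\nu(dz)$ with a positive measure $\nu$. Then
\[
\hat b_0(p)=\int2z\,F(pz)\,\nu(dz),\qquad F(y)=1-\frac{\sin y}y .
\]
Since $|yF'(y)|\le CF(y)$, the function $\hat b_0$ is differentiable away from $0$ and $|p\,\hat b_0'(p)|\le C\hat b_0(p)$. Near $0$ we conclude that $|e/\hat b_0|\le C|p|^{2-\alpha}$ and $|(e/\hat b_0)'|\le C|p|^{1-\alpha}$. The claim follows from $\hat b/\hat b_0=1+e/\hat b_0$.

Assume (B), and let $\beta>0$ be the limit of $|p|^{-\alpha}\hat b(p)$ at $0$. Choose $K$ so that
\[
K\int(1-\cos px)|x|^{-1-\alpha}\,dx=\beta|p|^\alpha,
\]
and take $k(x)=K\min(1,|x|^{-1-\alpha})$. Then
\[
\hat b_0(p)=\beta|p|^\alpha-K\int_{-1}^1(1-\cos px)(|x|^{-1-\alpha}-1)\,dx .
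\]
The last integral is $O(p^2)$ and its derivative is $O(|p|)$. So $|p|^{-\alpha}\hat b_0(p)$ is also Lipschitz near $0$, with the same limit $\beta$.
\end{proof}

\end{document}
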